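\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Binary RLDCs Cannot Beat the Katz--Trevisan Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A relaxed locally decodable code (RLDC) has a decoder that reads $q$ positions of a corrupted codeword and, with probability at least $2/3$, either returns the requested message bit or rejects. When Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan introduced these codes in 2004, they asked whether a $q$-query RLDC can encode $k$ bits into $n=o(k^{1+1/(q-1)})$ bits, and so beat the Katz--Trevisan bound for ordinary locally decodable codes. The best known lower bounds, due to Goldberg, Gur, and Saraogi, have exponent about $1+2/(3q)$ for nonadaptive decoders with perfect completeness, and about $1+1/(2q)$ for adaptive decoders with two-sided error.

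In this work, we answer the question in the negative. For every constant $q\ge3$, a binary $q$-query RLDC with perfect completeness and soundness error $1/3$ has length $n=\widetilde\Omega(k^{1+1/(q-2)})$. The code may be nonlinear and the decoder adaptive. We also obtain the exponent $1+1/\lfloor 15q/16\rfloor$ in this setting, the exponent $1+1/\lfloor 5q/4\rfloor$ for two-sided error, and bounds over every constant alphabet. The proof applies the resampling argument of Cheng, Li, and Mao to one band of query frequencies at a time, and uses it to turn the code into a quantum random access code.
\end{abstract}

\tableofcontents

\section{Introduction}
A locally decodable code (LDC) encodes a message so that each of its bits can be retrieved from a few positions of the codeword, even after a constant fraction of the codeword has been altered. Katz and Trevisan \cite{KT00} proved that $q$ queries force block length $n=\Omega(k^{1+1/(q-1)})$ for $k$-bit messages. Later work raised this to $\widetilde\Omega(k^{1+2/(q-2)})$, first for even $q$ \cite{KdW04} and recently for odd $q$ \cite{AGKM23,BHKL25,JM25}. All known constructions with constant $q$ have superpolynomial length.

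Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan \cite{BGHSV06} found that much shorter codes exist once the decoder may reject a corrupted word.

\begin{definition}[Relaxed LDCs]\label{def:rldc}
Let $0\le s<c\le1$. A map $C:\{0,1\}^k\to\Sigma^n$ is a $(q,\delta,c,s)$-\emph{RLDC} if some randomized algorithm $\Dec$, which makes at most $q$ adaptive queries and outputs $0$, $1$ or $\bot$, satisfies the following for all $x\in\{0,1\}^k$ and $i\in[k]$.
\begin{enumerate}
\item \textbf{(Completeness)} $\Pr[\Dec^{C(x)}(i)=x_i]\ge c$.
\item \textbf{(Soundness)} $\Pr[\Dec^{y}(i)=1-x_i]\le s$ whenever $y$ and $C(x)$ differ in at most $\delta n$ positions.
\end{enumerate}
\end{definition}

The setting of \cite{BGHSV06} is $\Sigma=\{0,1\}$, $c=1$ and $s=1/3$. They also ask that few indices be rejected, a requirement that our lower bounds do not need. Their construction has length $k^{1+O(1/q)}$ (see \cite{Gol24}), and they posed the following question.

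\begin{quote}
\emph{Is there a $q$-query RLDC of length $n=o(k^{1+1/(q-1)})$?}
\end{quote}

For $q=2$ the answer is no, since Block et al.\ \cite{BBC23} proved an exponential lower bound. For general $q$, Gur and Lachish \cite{GL21} and Dall'Agnol, Gur, and Lachish \cite{DGL23} showed $n\ge k^{1+\widetilde\Omega(1/q^2)}$. Goldberg, Gur, and Saraogi then determined the order of the exponent. They proved $n=\widetilde\Omega(k^{1+1/\lceil 3q/2\rceil})$ for nonadaptive decoders with $c=1$, $s=1/3$ \cite{GGS25}, and $n=\widetilde\Omega(k^{1+1/((2+\varepsilon)q)})$ for adaptive decoders with $c=2/3$, $s=1/3$ \cite{GGS26}. These bounds leave the question open. They also share a method, which is to simulate the decoder from a random sample of the codeword. That method stops at the Katz--Trevisan exponent even for ordinary LDCs, and it loses a further constant factor to the soundness error.

One motivation for the question was to separate RLDCs from LDCs. Gur, Minzer, Weissenberg, and Zheng \cite{GMWZ25} obtained a separation with three queries and length $\widetilde O(k^2)$ over a large constant alphabet. This length is above the threshold $k^{3/2}$ in the question.

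Another line of work asks when a relaxed decoder can be converted into an ordinary one. Grigorescu, Kumar, Manohar, and Mon \cite{GKMM25} did this for linear codes with soundness error exponentially small in $q$. Cheng, Li, and Mao \cite{CLM26} did it for nonlinear codes with a nonadaptive decoder, $c=1$ and $s<|\Sigma|^{-q}$. Such a conversion cannot resolve the length question, because at error $1/3$ and large constant $q$ there are RLDCs that are not LDCs at all \cite{GKMM25}.

In this paper we show that the main idea of \cite{CLM26} remains useful at error $1/3$, and we use it to resolve the question.

\subsection{Our results}
Throughout, $q$, $\delta>0$, $c$, $s$ and $|\Sigma|\ge2$ are constants, and hidden constants may depend on them. No theorem assumes linearity or nonadaptivity.

\begin{theorem}\label{thm:main}
For every $q\ge3$, every $(q,\delta,1,1/3)$-RLDC $C:\{0,1\}^k\to\{0,1\}^n$ satisfies
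\[
n=\Omega\Bigl((k/\log k)^{1+\frac1{q-2}}\Bigr).
\]
\end{theorem}

The exponent is strictly larger than $1+1/(q-1)$, so the answer to the question of \cite{BGHSV06} is negative for every $q\ge3$. The next theorem covers all alphabets and error parameters.

\begin{theorem}\label{thm:general}
Let $\alpha=\max\{5/8,\,1-1/|\Sigma|\}$. Every $(q,\delta,c,s)$-RLDC $C:\{0,1\}^k\to\Sigma^n$ satisfies
\[
k=O\bigl(n^{1-1/L}\log n\bigr),\qquad\text{where } L=\Bigl\lfloor\frac{\alpha q}{1-s/c}\Bigr\rfloor+1 .
\]
\end{theorem}

For binary codes and $q\ge3$, the table lists values of $e$ in bounds of the form $n=\widetilde\Omega(k^{1+1/e})$. Smaller values are stronger.
\[
\begin{array}{l|l|l}
\text{Parameters}&\text{Earlier work}&\text{This paper (adaptive)}\\\hline
c=1,\ s=1/3&\lceil 3q/2\rceil\ \text{(nonadaptive) \cite{GGS25}}&\min\{q-2,\lfloor 15q/16\rfloor\}\\
c=2/3,\ s=1/3&(2+\varepsilon)q\ \text{\cite{GGS26}}&\lfloor 5q/4\rfloor
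\end{array}
\]

Finally, as the soundness error decreases, our bound approaches the best known bound for ordinary LDCs.

\begin{theorem}\label{thm:small}
Let $h\ge1$ be an integer and suppose $s<c\,|\Sigma|^{-h}/(h+2)$. Every $(q,\delta,c,s)$-RLDC $C:\{0,1\}^k\to\Sigma^n$ satisfies
\[
k=O\bigl(n^{1-1/L}\log n\bigr),\qquad\text{where } L=\bigl\lceil(\tfrac12+\tfrac1h)q\bigr\rceil .
\]
\end{theorem}

The required error here is independent of $q$. In \cite{CLM26} the LDC exponent is attained exactly, but the error must be exponentially small in $q$.

We note three limitations. Our hidden constants grow exponentially with $q$, so for growing $q$ one should use \cite{GGS25,GGS26}. At $s=1/3$, we pass the Katz--Trevisan exponent in the original setting of \cite{BGHSV06}, but not for larger alphabets or for $c=2/3$. We also do not determine the optimal constant in the exponent $1+\Theta(1/q)$.

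\subsection{Techniques overview}
In this overview the code is binary and the target index $i$ is fixed.

\paragraph{Summary of techniques in \cite{CLM26}.}
Following \cite{GKMM25}, call a coordinate heavy if the decoder reads it much more often than average. There are few heavy coordinates, so replacing all of them by uniformly random bits is a legal corruption. A query set with $a$ heavy coordinates then sees any prescribed values on them with probability $2^{-a}$. Soundness thus controls what the light coordinates reveal on their own, at the price of a factor $2^{-a}$. Whether the light part of a query set is useful depends on the codeword, so the query distribution is left unchanged and the accounting is done separately for each codeword. Since $a$ can be as large as $q$, the argument needs $s<2^{-q}$.

\paragraph{Summary of techniques in \cite{GL21,GGS25,GGS26}.}
These works keep each coordinate of the codeword with probability $p$ and try every assignment $\kappa$ to the heavy coordinates. For each $\kappa$ they estimate how the decoder would behave. No $\kappa$ makes a wrong answer likely, and the true $\kappa$ makes the right answer likely. Hence the sample determines each message bit, and $k=O(pn)$. The estimates must hold for exponentially many $\kappa$ at once, which requires a gap between the frequencies of heavy and light coordinates. In \cite{GGS25} the gap is found by sorting coordinates into bands of geometrically decreasing frequency. Each query can spoil one candidate threshold, so more than $q$ bands are needed.

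\paragraph{Resampling one band.}
We use $L$ bands, where consecutive bands differ in frequency by a factor of about $n^{1/L}$. At level $\ell$ we treat coordinates in three ways. We try all assignments to the bands before $\ell$, we \emph{resample} band $\ell$ as in \cite{CLM26}, and we estimate the contribution of the later bands. Resampling creates the gap that estimation needs. Its price is $2^{-a_\ell}$, where $a_\ell$ counts the queries in band $\ell$ alone. This count is $O(1)$ on average when $L=\Theta(q)$, which is why constant soundness suffices. A lone query now spoils half of a level.

\paragraph{Two queries per band.}
Resampling does little against several queries in one band. For these we replace the random sample by a product quantum state of entropy $O(pn\log(1/p))$. As in the work of Kerenidis and de Wolf \cite{KdW04}, the state handles queries in pairs, so it tolerates two queries per band. We list the remaining queries by decreasing frequency and assign them alternately to the row side and the column side of a matrix $M_\kappa$. This is a weighted form of the Kikuchi matrices used in \cite{AGKM23}.

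The matrices $M_\kappa$ need not commute, and there are exponentially many of them. We prove a bound on their $2t$-th moments for $t$ proportional to the length of $\kappa$, and then measure the single matrix
\[
F=\Bigl(\sum_\kappa M_\kappa^{2t}\Bigr)^{1/2t},
\]
which acts as their maximum. This expression goes back to Kato \cite{Kat79}, and its role here resembles that of the quantum OR lemma \cite{HLM17}. Measuring $F$ predicts $x_i$ with constant advantage, so Nayak's argument \cite{Nay99} bounds $k$ by the entropy of the state.

The worst configuration is a band with three queries. It spoils one level completely and $7/8$ of another, which is $5/8$ of a level per query. At error $1/3$ we can afford to lose just under $2/3$ of the levels. Since $5/8<2/3$, fewer than $q$ levels suffice.

\subsection{Outline of the Paper}
Section~\ref{sec:pre} sets up decision trees and the facts we need about quantum states. Section~\ref{sec:core} proves the reduction to random access codes. Section~\ref{sec:lb} counts spoiled levels and derives Theorems~\ref{thm:main}--\ref{thm:small}.

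\section{Preliminaries}\label{sec:pre}

\subsection{Basic notation}
Logarithms are to base two, $\mathsf H$ is the binary entropy function, and $\widetilde O,\widetilde\Omega$ hide polylogarithmic factors. All vectors and matrices are real and finite-dimensional, and $\|\cdot\|$ is the Euclidean norm. We write $A\preceq B$ if $B-A$ is positive semidefinite. The standard basis of a qubit $\mathbb R^2$ is $|0\rangle,|1\rangle$.

\subsection{Relaxed decoders and their views}
For a fixed index $i$, the decoder is a distribution over deterministic decision trees of depth at most $q$. We may assume that no path repeats a coordinate. A \emph{view} $\lambda$ is a leaf of a tree in the support. It has a query set $Q(\lambda)\subseteq[n]$, answers $\lambda_j\in\Sigma$ for $j\in Q(\lambda)$, and an output $\out(\lambda)$. Its mass $\mu(\lambda)>0$ is the probability of its tree. A word $y$ \emph{agrees} with $\lambda$ if $y_j=\lambda_j$ for all $j\in Q(\lambda)$. Thus
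\begin{equation}\label{eq:views}
\Pr[\Dec^y(i)=b]=\sum_{\lambda:\,\out(\lambda)=b}\mu(\lambda)\,\one[y\text{ agrees with }\lambda],
\qquad \sum_\lambda\mu(\lambda)\le|\Sigma|^q .
\end{equation}
Since $s<c$, the map $C$ is injective, so $k\le n\log|\Sigma|$. We may therefore assume that $n$ exceeds any given constant.

\subsection{Matrix powers and random access codes}

\begin{proposition}[L\"owner--Heinz; see {\cite[Chapter V]{Bha97}}]\label{prop:lh}
If $0\preceq A\preceq B$ and $0<r\le1$, then $A^r\preceq B^r$.
\end{proposition}

The next statement is the entropy form of Nayak's bound. We include its derivation from standard facts of quantum information, for which see \cite{NC00}.

\begin{proposition}[{\cite{Nay99}}]\label{prop:rac}
Let $x$ be uniform in $\{0,1\}^k$, and let $\varphi_x$ be unit vectors on $N$ qubits. Suppose that in every $\varphi_x$, each qubit gives outcome $1$ in the standard basis with probability at most $p\le1/2$. Suppose also that for each $i$ there is a symmetric matrix $F_i$ with $\|F_i\varphi_x\|\le4$ for all $x$ and
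\[
\E\bigl[\ip{\varphi_x}{F_i\varphi_x}\mid x_i=1\bigr]-\E\bigl[\ip{\varphi_x}{F_i\varphi_x}\mid x_i=0\bigr]\ge\eta>0.
\]
Then $k=O(N\,\mathsf H(p)/\eta^4)$.
\end{proposition}

\begin{proof}
Measure the observable $F_i$, and let $P_b$ be the distribution of the resulting eigenvalue given $x_i=b$. Both distributions have second moment at most $16$. If $\Delta$ is their total variation distance, Cauchy--Schwarz gives
\[
\eta^2\le\sum_u u^2\bigl(P_1(u)+P_0(u)\bigr)\cdot\sum_u|P_1(u)-P_0(u)|\le64\Delta .
\]
So $x_i$ can be guessed with probability $(1+\Delta)/2$. By Fano's inequality and Holevo's theorem, the quantum mutual information between $x_i$ and the state is at least $1-\mathsf H((1+\Delta)/2)=\Omega(\eta^4)$.

The bits $x_i$ are independent, so the sum of these $k$ quantities is at most the mutual information between $x$ and the state. That equals the von Neumann entropy of $\E[\varphi_x\varphi_x^\T]$. By subadditivity it is at most the sum of the entropies of the $N$ qubits. Each of these is at most the entropy of its diagonal, and hence at most $\mathsf H(p)$.
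\end{proof}

\section{From RLDCs to Quantum Random Access Codes}\label{sec:core}
Fix a $(q,\delta,c,s)$-RLDC $C:\{0,1\}^k\to\Sigma^n$ and a constant integer $L\ge1$. Put
\[
\Gamma=q|\Sigma|^q,\qquad R=(\delta n/\Gamma)^{1/L}.
\]
We assume that $n$ is large enough that $R>1$. The objects defined next depend on the index $i$, which we suppress.

\paragraph{Bands of coordinates.}
As in \cite{DGL23}, we count all branches of the decision trees, so that frequencies do not depend on the input. Let
\[
\pi(j)=\sum_{\lambda:\,j\in Q(\lambda)}\mu(\lambda).
\]
By \eqref{eq:views}, $\sum_j\pi(j)\le\Gamma$. Define
\[
H_0=\emptyset,\qquad H_\ell=\{j:\pi(j)>R^{-\ell}\}\quad(1\le\ell\le L),\qquad H_{L+1}=[n].
\]
The \emph{bands} are the sets $B_\ell=H_\ell\setminus H_{\ell-1}$ for $1\le \ell\le L+1$. We have
\begin{equation}\label{eq:bands}
|H_\ell|\le\Gamma R^\ell\le\delta n\quad(0\le\ell\le L),
\qquad \pi(j)\le R^{-(\ell-1)}\quad(j\in B_\ell,\ \ell\ge2).
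\end{equation}

\begin{definition}[Profiles and scores]\label{def:score}
The \emph{profile} of a view $\lambda$ is the vector $(a_1,\dots,a_{L+1})$ with $a_\ell=|Q(\lambda)\cap B_\ell|$. A level $\ell\in[L]$ is \emph{good} for $\lambda$ if
\[
a_{\ell+1}+\dots+a_{\ell+r}\le2r\qquad\text{for all }1\le r\le L+1-\ell,
\]
and \emph{bad} otherwise. Set $w_\ell(\lambda)=|\Sigma|^{-a_\ell}$ if $\ell$ is good, and $w_\ell(\lambda)=0$ if it is bad.

The \emph{honest view} for $i$ is the random view reached by $\Dec^{C(x)}(i)$, where $x$ is uniform subject to $x_i=1$. With $\lambda$ the honest view, define
\[
\score(i,\ell)=\E\bigl[\one[\out(\lambda)=1]\cdot w_\ell(\lambda)\bigr].
\]
\end{definition}

\begin{example}
Take $\Sigma=\{0,1\}$, $L=4$ and the profile $(1,0,3,0,1)$. Level $2$ is bad because $a_3>2$, and the other levels are good. Hence $(w_1,w_2,w_3,w_4)=(\frac12,0,\frac18,1)$. The query in $B_1$ costs $1/2$, the three queries in $B_3$ cost $15/8$ together, and the query in the last band costs nothing.
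\end{example}

The main result of this section is the following.

\begin{theorem}\label{thm:core}
Let $\varepsilon\in(0,1]$ be a constant. Suppose that every $i\in[k]$ has a level $\ell\in[L]$ with $\score(i,\ell)\ge s+\varepsilon$. Then $k=O(n^{1-1/L}\log n)$.
\end{theorem}

\paragraph{Spread families and product states.}
Let $V$ be a finite set. A \emph{family} on $V$ is a finite list of tuples $e$, each consisting of at most $q$ distinct elements of $V$. Tuples may be empty or repeated. They carry positive weights $\nu(e)$ with total at most $\Gamma$. The degree $\deg(v)$ is the total weight of the tuples containing $v$. The family defines the polynomial
\[
P(z)=\sum_e\nu(e)\prod_{v\in e}z_v,\qquad z\in\{0,1\}^V .
\]
We call the family $(p,D)$-\emph{spread} if, whenever $v$ occupies position $u$ of one of its tuples,
\begin{equation}\label{eq:spread}
\deg(v)\le p^{\lceil u/2\rceil}/D .
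\end{equation}
For $p\in(0,1/2]$ and $z\in\{0,1\}^V$, define
\[
\phi_0=|0\rangle,\qquad \phi_1=\sqrt{1-p}\,|0\rangle+\sqrt p\,|1\rangle,\qquad \Phi_z=\bigotimes_{v\in V}\phi_{z_v}.
\]

\paragraph{The families of a decoder.}
From now on $V=[n]\times\Sigma$. A word $y$ is represented by $z(y)\in\{0,1\}^V$, where $z(y)_{(j,\sigma)}=\one[y_j=\sigma]$.

Fix $i$, a level $\ell$, and an assignment $\kappa\in\Sigma^{H_{\ell-1}}$. The family $\mathcal F_\kappa$ has one tuple for each view $\lambda$ such that
\begin{itemize}
\item $\out(\lambda)=1$ and level $\ell$ is good for $\lambda$;
\item $\lambda_j=\kappa_j$ for all $j\in Q(\lambda)\cap H_{\ell-1}$.
\end{itemize}
The tuple lists the pairs $(j,\lambda_j)$ with $j\in Q(\lambda)\setminus H_\ell$, in nondecreasing order of band index. Its weight is $\mu(\lambda)w_\ell(\lambda)$. The total weight is at most $\Gamma$ by \eqref{eq:views}. Let $P_\kappa$ be the polynomial of $\mathcal F_\kappa$.

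We use three lemmas, whose proofs follow the proof of the theorem.

\begin{lemma}\label{lem:resample}
Let $y=C(x)$. For every $\kappa$ we have $P_\kappa(z(y))\le1$, and if $x_i=0$ then $P_\kappa(z(y))\le s$. For $\kappa=y|_{H_{\ell-1}}$ we have
\[
P_\kappa(z(y))\ge\E\bigl[\one[\out(\lambda)=1]\cdot w_\ell(\lambda)\bigr],
\]
where $\lambda$ is the view reached by $\Dec^y(i)$.
\end{lemma}

\begin{lemma}\label{lem:moment}
For every $\eta>0$ there is $\xi=\xi(q,\Gamma,\eta)\in(0,1/2]$ with the following property. Let $p\le\xi$, and let $P$ be the polynomial of a $(p,D)$-spread family. Then there is a symmetric matrix $M$ such that, for all $z\in\{0,1\}^V$ and all integers $1\le t\le\xi D$,
\[
\ip{\Phi_z}{M\Phi_z}=P(z)\qquad\text{and}\qquad\|M^t\Phi_z\|\le(P(z)+\eta)^t .
\]
\end{lemma}

\begin{lemma}\label{lem:max}
Let $M_1,\dots,M_J$ be symmetric matrices, let $t\ge1$ be an integer, and let $F=(\sum_\kappa M_\kappa^{2t})^{1/2t}$. Every unit vector $\varphi$ satisfies
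\[
\max_\kappa\ip{\varphi}{M_\kappa\varphi}\le\ip{\varphi}{F\varphi}\le\|F\varphi\|\le J^{1/2t}\max_\kappa\|M_\kappa^t\varphi\|^{1/t}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Put $\eta=\varepsilon/4$ and take $\xi$ from Lemma~\ref{lem:moment}. Define
\[
t_0=\frac{2\Gamma\log|\Sigma|}{\eta},\qquad K=\frac{t_0}{\xi},\qquad p=\frac KR .
\]
Here $K\ge1$ is a constant, so $p\le\xi$ for large $n$. Encode $x$ by the state $\varphi_x=\Phi_{z(C(x))}$ on $n|\Sigma|$ qubits. This state does not depend on $i$.

Fix $i$ and a level $\ell$ with $\score(i,\ell)\ge s+\varepsilon$. Let
\[
D=KR^{\ell-1},\qquad t=\bigl\lceil\Gamma R^{\ell-1}\log|\Sigma|/\eta\bigr\rceil .
\]
Then $t\le t_0R^{\ell-1}=\xi D$. By \eqref{eq:bands}, the number $J=|\Sigma|^{|H_{\ell-1}|}$ of assignments $\kappa$ satisfies $J^{1/2t}\le2^{\eta/2}\le1+\eta$.

We check that each $\mathcal F_\kappa$ is $(p,D)$-spread. Suppose $v=(j,\sigma)$ occupies position $u$ in the tuple of a view $\lambda$, and $j\in B_{\ell+r}$ with $r\ge1$. The tuple is sorted and $\ell$ is good for $\lambda$, so
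\[
u\le a_{\ell+1}+\dots+a_{\ell+r}\le2r .
\]
Thus $r\ge\lceil u/2\rceil$, and \eqref{eq:bands} gives
\[
\deg(v)\le\pi(j)\le R^{-(\ell-1)}R^{-r}\le R^{-(\ell-1)}(p/K)^{\lceil u/2\rceil}\le p^{\lceil u/2\rceil}/D .
\]

Let $M_\kappa$ be the matrix that Lemma~\ref{lem:moment} assigns to $\mathcal F_\kappa$, and set $F_i=(\sum_\kappa M_\kappa^{2t})^{1/2t}$. Lemmas~\ref{lem:moment} and~\ref{lem:max} show that, for every $x$,
\[
\max_\kappa P_\kappa(z(C(x)))\le\ip{\varphi_x}{F_i\varphi_x}\le\|F_i\varphi_x\|\le(1+\eta)\Bigl(\max_\kappa P_\kappa(z(C(x)))+\eta\Bigr).
\]
Lemma~\ref{lem:resample} now has three consequences.
\begin{enumerate}
\item For every $x$, we have $\|F_i\varphi_x\|\le(1+\eta)^2\le4$.
\item If $x_i=0$, then $\ip{\varphi_x}{F_i\varphi_x}\le(1+\eta)(s+\eta)\le s+3\eta$.
\item The average of $\ip{\varphi_x}{F_i\varphi_x}$ over all $x$ with $x_i=1$ is at least $\score(i,\ell)\ge s+4\eta$.
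\end{enumerate}
Proposition~\ref{prop:rac} therefore applies, and gives $k=O(n\,\mathsf H(K/R))=O(n^{1-1/L}\log n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:resample}: Resampling one band}
This is the step in which we use the argument of \cite{CLM26}.

\begin{proof}[Proof of Lemma~\ref{lem:resample}]
Let $\widetilde y$ be the random word that equals $\kappa$ on $H_{\ell-1}$, is uniformly random on $B_\ell$, and equals $y$ outside $H_\ell$. It differs from $y$ in at most $|H_\ell|\le\delta n$ positions.

Consider a view $\lambda$. If $\lambda$ matches $\kappa$ on $H_{\ell-1}$ and matches $y$ outside $H_\ell$, then $\widetilde y$ agrees with $\lambda$ with probability $|\Sigma|^{-a_\ell}$. Otherwise this probability is zero. Hence
\[
P_\kappa(z(y))=\sum_{\substack{\lambda:\ \out(\lambda)=1\\ \ell\text{ good for }\lambda}}\mu(\lambda)\Pr[\widetilde y\text{ agrees with }\lambda]\le\Pr\bigl[\Dec^{\widetilde y}(i)=1\bigr],
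\]
where the inequality follows from \eqref{eq:views}. The right side is at most $1$, and by soundness it is at most $s$ when $x_i=0$.

Now let $\kappa=y|_{H_{\ell-1}}$. Every view that has output $1$ and agrees with $y$ contributes $\mu(\lambda)w_\ell(\lambda)$ to $P_\kappa(z(y))$. All other contributions are nonnegative. This proves the last claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:moment}: Bounding high moments}
We show that $M$ is close to the scalar $P(z)$ on vectors that differ from $\Phi_z$ in few qubits.

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Let $Y_v$ act as $|0\rangle\langle1|/\sqrt{p(1-p)}$ on qubit $v$ and as the identity on the other qubits. For $X\subseteq V$, write $Y_X=\prod_{v\in X}Y_v$ and $z_X=\prod_{v\in X}z_v$. Let $X_1(e)$ and $X_2(e)$ be the sets of entries of $e$ in odd and in even positions, respectively. Define
\[
M=\frac12\sum_e\nu(e)\Bigl(Y_{X_1(e)}^\T Y_{X_2(e)}+Y_{X_2(e)}^\T Y_{X_1(e)}\Bigr).
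\]
On a single qubit, $\ip{\phi_b}{Y\phi_b}=b$ for $b\in\{0,1\}$. The sets $X_1(e)$ and $X_2(e)$ are disjoint and $\Phi_z$ is a product state. It follows that $\ip{\Phi_z}{M\Phi_z}=P(z)$.

\medskip\noindent\emph{A basis adapted to $z$.}
Fix $z$. Let $\psi_0=|1\rangle$ and $\psi_1=-\sqrt p\,|0\rangle+\sqrt{1-p}\,|1\rangle$. On qubit $v$ we use the orthonormal basis $(\phi_{z_v},\psi_{z_v})$. For $S\subseteq V$, let $\Psi_S$ be the product vector with factor $\psi_{z_v}$ for $v\in S$ and $\phi_{z_v}$ for $v\notin S$. These vectors form an orthonormal basis, and $\Psi_\emptyset=\Phi_z$. Put
\[
U_m=\mathrm{span}\{\Psi_S:|S|\le m\}.
\]
In the basis of qubit $v$, the operator $E_v=Y_v-z_vI$ has the matrix
\[
\begin{pmatrix}0&1/\sqrt{p(1-p)}\\0&0\end{pmatrix}\ \text{ if }z_v=0,
\qquad
\begin{pmatrix}0&\sqrt{(1-p)/p}\\-\sqrt{p/(1-p)}&-2\end{pmatrix}\ \text{ if }z_v=1 .
\]
Since $p\le1/2$, in both cases the first column has squared norm at most $2p$ and the second at most $3/p$. Using $\|f+f'\|^2\le2\|f\|^2+2\|f'\|^2$, we get
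\[
E_v^\T E_v\preceq G_v:=\mathrm{diag}(4p,\ 6/p).
\]
Let $X\subseteq V$ have size at most $q$, and put $N_X=Y_X-z_XI$. Expanding the product gives
\[
N_X=\sum_{\emptyset\ne A\subseteq X}z_{X\setminus A}\prod_{v\in A}E_v .
\]
Tensor products preserve the order on positive semidefinite matrices. So Cauchy--Schwarz gives, for every vector $f$,
\begin{equation}\label{eq:diag}
\|N_Xf\|^2\le2^q\sum_{\emptyset\ne A\subseteq X}\Bigl\langle f,\prod_{v\in A}G_v\,f\Bigr\rangle
=2^q\Bigl\langle f,\Bigl(\prod_{v\in X}(I+G_v)-I\Bigr)f\Bigr\rangle .
\end{equation}
The last operator is diagonal in the basis $(\Psi_S)$, with entries
\[
g_X(S)=(1+6/p)^{|X\cap S|}(1+4p)^{|X\setminus S|}-1 .
\]

\medskip\noindent\emph{Summing over the family.}
Fix $b\in\{1,2\}$ and $S\subseteq V$. Consider a tuple $e$, and let $X=X_b(e)$. If $X\cap S=\emptyset$, then
\[
g_X(S)\le(1+4p)^q-1\le5^qp .
\]
Otherwise let $v$ be the last entry of $e$ that lies in $X\cap S$, and let $u$ be its position. The set $X$ takes every second entry of $e$, so $|X\cap S|\le\lceil u/2\rceil$. By \eqref{eq:spread},
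\[
g_X(S)\le7^qp^{-\lceil u/2\rceil}\le\frac{7^q}{D\deg(v)} .
\]
Charging each tuple of the second kind to its element $v\in S$, we obtain
\[
\sum_e\nu(e)\,g_{X_b(e)}(S)\le5^qp\Gamma+\sum_{v\in S:\,\deg(v)>0}\ \sum_{e\ni v}\frac{7^q\nu(e)}{D\deg(v)}\le7^q\Bigl(p\Gamma+\frac{|S|}{D}\Bigr).
\]
Set $m=qt$, and recall that $p\le\xi$ and $t\le\xi D$. Together with \eqref{eq:diag}, this shows that every unit vector $f\in U_m$ satisfies
\begin{equation}\label{eq:theta}
\sum_e\nu(e)\|N_{X_b(e)}f\|^2\le\theta^2,\qquad\text{where }\theta^2:=14^q(\Gamma+q)\,\xi .
\end{equation}
We choose $\xi\le1/2$ so small that $\theta^2+2\sqrt\Gamma\,\theta\le\eta$. This choice depends only on $q$, $\Gamma$ and $\eta$.

\medskip\noindent\emph{Iterating $M$.}
Let $f,f'\in U_m$ be unit vectors. Abbreviating $X_b=X_b(e)$, we have
\[
\ip{Y_{X_1}f'}{Y_{X_2}f}-z_{X_1}z_{X_2}\ip{f'}{f}
=\ip{N_{X_1}f'}{N_{X_2}f}+z_{X_1}\ip{f'}{N_{X_2}f}+z_{X_2}\ip{N_{X_1}f'}{f}.
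\]
The same identity holds with $X_1$ and $X_2$ exchanged. Multiply by $\nu(e)$ and sum over $e$. By Cauchy--Schwarz, \eqref{eq:theta} and $\sum_e\nu(e)\le\Gamma$,
\begin{equation}\label{eq:close}
\bigl|\ip{f'}{(M-P(z)I)f}\bigr|\le\theta^2+2\sqrt\Gamma\,\theta\le\eta .
\end{equation}
Each term of $M$ acts on at most $q$ qubits, so $M^r\Phi_z\in U_{qr}$ for every $r\ge0$. For $0\le r<t$, both $M^r\Phi_z$ and $M^{r+1}\Phi_z$ therefore lie in $U_m$. Applying \eqref{eq:close} in their directions gives
\[
\|M^{r+1}\Phi_z\|\le(P(z)+\eta)\|M^r\Phi_z\| .
\]
The lemma follows by induction on $r$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:max}: Taking the maximum over all guesses}
\begin{proof}[Proof of Lemma~\ref{lem:max}]
Let $A=\sum_\kappa M_\kappa^{2t}$. For each $\kappa$ we have $0\preceq M_\kappa^{2t}\preceq A$. Proposition~\ref{prop:lh} gives
\[
M_\kappa\preceq(M_\kappa^{2t})^{1/2t}\preceq F,
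\]
which proves the first inequality. The second is Cauchy--Schwarz. For the third, expand $\varphi$ in an eigenbasis of $A$ and use the concavity of $u\mapsto u^{1/t}$:
\[
\|F\varphi\|^2=\ip{\varphi}{A^{1/t}\varphi}\le\ip{\varphi}{A\varphi}^{1/t}=\Bigl(\sum_\kappa\|M_\kappa^t\varphi\|^2\Bigr)^{1/t}\le J^{1/t}\max_\kappa\|M_\kappa^t\varphi\|^{2/t}.\qedhere
\]
\end{proof}

\section{Block Length Lower Bounds}\label{sec:lb}
By Theorem~\ref{thm:core}, it remains to find a level whose score exceeds $s$. This is a counting problem about profiles, analogous to the token argument of \cite{GGS25}.

\subsection{Counting spoiled levels}
Fix a view with profile $(a_1,\dots,a_{L+1})$, and declare the index $L+1$ good. Cut $\{1,\dots,L+1\}$ immediately after each good index. We call the resulting intervals \emph{blocks}. The block containing $L+1$ is the \emph{last} block, and the others are \emph{ordinary}. The \emph{size} of a block is the sum of $a_\ell$ over it. The sizes add up to at most $q$.

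\begin{lemma}\label{lem:blocks}
An ordinary block of size $m$ has at most $\max\{1,\lceil m/2\rceil\}$ levels, and the values $w_\ell$ on it sum to at least $|\Sigma|^{-m}$. If the last block has size $m$, then it contains at most $\max\{0,(m-1)/2\}$ levels of $[L]$.
\end{lemma}

\begin{proof}
Consider a block $\{g-b,\dots,g\}$, in which $g$ is the only good index. We claim that every bad $\ell$ in the block satisfies
\begin{equation}\label{eq:busy}
a_{\ell+1}+\dots+a_g\ge2(g-\ell)+1 .
\end{equation}
We use downward induction on $\ell$. Since $\ell$ is bad, there is $r\ge1$ with $a_{\ell+1}+\dots+a_{\ell+r}\ge2r+1$. If $\ell+r\ge g$, subtract the inequality $a_{g+1}+\dots+a_{\ell+r}\le2(\ell+r-g)$, which holds because $g$ is good. If $\ell+r<g$, add \eqref{eq:busy} for the bad index $\ell+r$. In both cases \eqref{eq:busy} follows.

Taking $\ell=g-b$ shows that either $b=0$ or $m\ge2b+1$. This gives both bounds on the number of levels. In an ordinary block we also have $w_g=|\Sigma|^{-a_g}\ge|\Sigma|^{-m}$.
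\end{proof}

Define $\loss(\lambda)=\sum_{\ell=1}^L(1-w_\ell(\lambda))$. By Lemma~\ref{lem:blocks}, an ordinary block of size $m$ contributes at most
\[
d(m):=\max\{1,\lceil m/2\rceil\}-|\Sigma|^{-m}
\]
to the loss, and a last block of size $m$ contributes at most $m/2$.

For $|\Sigma|=2$, the values $d(0),\dots,d(4)$ are $0,\frac12,\frac34,\frac{15}8,\frac{31}{16}$. For $m\ge5$ we have $d(m)\le(m+1)/2\le(5m-1)/8$. Hence in the binary case
\begin{equation}\label{eq:d}
d(m)\le\frac{5m}{8}\quad\text{for all }m,\qquad d(m)\le\frac{5m-1}8\quad\text{for }m\notin\{0,3\}.
\end{equation}
For $|\Sigma|\ge3$, we have $d(0)=0$, $d(1)=1-1/|\Sigma|$, and $d(m)\le2m/3$ for $m\ge2$. So for every alphabet, $d(m)\le\alpha m$ with $\alpha=\max\{5/8,1-1/|\Sigma|\}$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Summing over blocks gives $\loss(\lambda)\le\alpha q$ for every view. The honest view has output $1$ with probability at least $c$. Hence, for every $i$,
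\[
\frac1L\sum_{\ell=1}^L\score(i,\ell)\ge c\Bigl(1-\frac{\alpha q}L\Bigr).
\]
Since $L>\alpha q/(1-s/c)$, the right side is a constant larger than $s$. Theorem~\ref{thm:core} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\beta=\frac12+\frac1{2h}$. Consider a block of size $m$ that contains $b$ levels of $[L]$. We claim that the values $w_\ell$ on these levels sum to at least $|\Sigma|^{-h}(b-\beta m)$.

For the last block, and for an ordinary block with $m\ge h$, Lemma~\ref{lem:blocks} gives $b\le\beta m$, so the claim is trivial. For an ordinary block with $m<h$, the lemma gives $b-\beta m\le1$ and a sum of at least $|\Sigma|^{-h}$. This proves the claim.

Adding over blocks yields $\sum_\ell w_\ell(\lambda)\ge|\Sigma|^{-h}(L-\beta q)$ for every view. Since $L\ge(\frac12+\frac1h)q$,
\[
\frac1L\sum_{\ell=1}^L\score(i,\ell)\ge c\,|\Sigma|^{-h}\Bigl(1-\frac{\beta q}{L}\Bigr)\ge\frac{c\,|\Sigma|^{-h}}{h+2}>s .
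\]
Theorem~\ref{thm:core} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: Passing the Katz--Trevisan exponent}
For $q\ge17$ the theorem already follows from Theorem~\ref{thm:general}. To cover every $q\ge3$, we use one more observation: most views must spend a query on the last band.

\begin{lemma}\label{lem:top}
If $c=1$, then the honest view has $a_{L+1}=0$ with probability at most $s$.
\end{lemma}

\begin{proof}
Fix $x$ with $x_i=1$, and let $x'$ be $x$ with bit $i$ flipped. Let $y$ equal $C(x)$ on $H_L$ and $C(x')$ elsewhere. By \eqref{eq:bands}, $y$ differs from $C(x')$ in at most $\delta n$ positions. Any tree that reads only coordinates of $H_L$ on input $C(x)$ reaches the same leaf on input $y$. That leaf has output $1=1-x'_i$. Soundness for $x'$ bounds the probability of such trees by $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L=q-1$. We show that every $i$ has a level with score at least $1/3+\varepsilon$, for some $\varepsilon=\varepsilon(q)>0$. Theorem~\ref{thm:core} then gives $k=O(n^{1-1/(q-1)}\log n)$. This is the stated bound, because either $n\ge k^2$ or $\log n=O(\log k)$. Since $c=1$, we have $\score(i,\ell)=\E[w_\ell(\lambda)]$ for the honest view $\lambda$.

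\medskip\noindent\emph{The case $q\ne4$.}
Let $f(m)$ be the maximum of $\sum_rd(m_r)$ over all lists of positive integers $m_r$ with sum at most $m$. Then $f$ is nondecreasing, $f(2)=1$, and \eqref{eq:d} gives
\[
f(m)\le\frac{5m}8\quad\text{for all }m,\qquad f(m)\le\frac{5m-1}8\quad\text{if }3\nmid m .
\]
If $a_{L+1}=0$, then level $L$ is good and the last block contributes nothing, so $\loss(\lambda)\le f(q)$. If $a_{L+1}\ge1$, then the last block has size $m\ge1$ and contributes at most $(m-1)/2=(m-1)d(1)$. In this case $\loss(\lambda)\le f(q-1)$. By Lemma~\ref{lem:top},
\[
\E[\loss(\lambda)]\le\frac{2f(q-1)+f(q)}3 .
\]
The average of the scores is $1-\E[\loss(\lambda)]/(q-1)$. So it suffices to check that $2f(q-1)+f(q)<2(q-1)$, which the following table does.
\[
\begin{array}{c|c|c}
q&\text{upper bound on }2f(q-1)+f(q)&2(q-1)\\\hline
3&2+15/8=31/8&4\\
5&19/4+3=31/4&8\\
6&6+15/4=39/4&10\\
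\ge7&(15q-10)/8&(16q-16)/8
\end{array}
\]

\medskip\noindent\emph{The case $q=4$.}
Here $L=3$, and we weight the levels unequally. Let $W=3w_1+2w_2+3w_3$. We claim that $W\ge13/4$ if $a_4\ge1$, and that $W\ge7/4$ always. With at most four queries, level $\ell$ is bad exactly when $a_{\ell+1}\ge3$. In particular at most one level is bad.
\begin{enumerate}
\item \textbf{No level is bad.} Since $2^{-a}\ge1-a/2$ for integers $a\ge0$, we have $W\ge8-\frac32(a_1+a_2+a_3)$. This is at least $7/2$ if $a_4\ge1$, and at least $2$ in any case.
\item \textbf{$a_4\ge3$.} Then $a_1+a_2\le1$, so $W\ge7/2$.
\item \textbf{$a_3\ge3$.} If $a_4\ge1$, the profile is $(0,0,3,1)$ and $W=27/8$. Otherwise either $a_1=0$ and $W\ge3$, or the profile is $(1,0,3,0)$ and $W=15/8$.
\item \textbf{$a_2\ge3$.} If $a_4\ge1$, the profile is $(0,3,0,1)$ and $W=13/4$. Otherwise either $a_3=0$ and $W\ge3$, or the profile is $(0,3,1,0)$ and $W=7/4$.
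\end{enumerate}
This proves the claim. By Lemma~\ref{lem:top},
\[
\E[W]\ge\frac23\cdot\frac{13}4+\frac13\cdot\frac74=\frac{11}4 .
\]
The three weights sum to $8$, so some level has score at least $11/32>1/3$.
\end{proof}

\end{document}
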